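# Disconnectedness and Murphy's law for toric Hilbert schemes of monomial curves and for G-Hilbert schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a cyclic group $G\subset SL_{14}$ whose $G$-Hilbert scheme has an isolated point, and a monomial curve in $\mathbb A^{15}$ whose toric Hilbert scheme has an isolated point. Both schemes are therefore disconnected. We then determine the singularity types of toric Hilbert schemes: they are exactly those defined by monomials and differences of monomials. All of them occur for monomial curves, and for cyclic groups, in a fixed number of variables. In that fixed number of variables, the number of connected components is unbounded.

## 1. Introduction

Let $A=(a_1,\dots,a_n)$ be a list of vectors defining a positive grading of a polynomial ring $S$. The *toric Hilbert scheme* $H_A$ parametrises the graded quotients of $S$ that have rank one in every degree of $\mathbb NA$ [PS, HS]. When the $a_i$ are positive integers, this is Arnold's original problem of classifying $A$-graded algebras [A], and the toric ideal defines a monomial curve.

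For integers $a_i$ generating $\mathbb Z/N$, let $\operatorname{Hilb}(A;N)$ parametrise the $\mathbb Z/N$-graded quotients of $S$ of rank one in every degree. This is the $G$-Hilbert scheme, the moduli space of all $G$-clusters, for $G=\frac1N(a_1,\dots,a_n)$.

Both schemes are defined over $\mathbb Z$. Over any field, each has a *distinguished point*: the ideal generated by all differences of monomials of equal degree. It lies on the *coherent component*.

### Previous results

For three positive integers, every $A$-graded algebra is coherent [A, KPR]. More generally, both schemes are smooth and irreducible when the lattice of relations has rank two [MT]. Sturmfels found non-coherent algebras for $A=(1,3,4,7)$ and described the parameter space by binomial equations [St1, St2]. The coherent component can be non-normal [SST]. Birkner [B] gave a construction of the polytope of each non-coherent component. This leaves the question of what geometry these components can have.

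Santos [Sa] constructed disconnected toric Hilbert schemes. His smaller example has 26 variables and a grading of rank six. His method detects disconnectedness through triangulations, so it gives no information for rank one gradings or finite groups. Cid-Ruiz [C] recently found disconnected bigraded Hilbert schemes in five variables, for Hilbert functions that are not toric.

Bridgeland, King and Reid proved that $G$-Hilb is irreducible for $G\subset SL_3$. They noted that it was not known to be "irreducible or even connected in general" [BKR, §1]. Reducible examples were found in [CMT]. We know of no earlier disconnected example, either for a finite linear group or for a monomial curve.

Vakil's Murphy's law [V] holds for Hilbert function strata [E] and, up to retraction, for points in $\mathbb A^{16}$ [J]. Those results use graded pieces of large dimension and do not apply here.

### New results

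**Theorem A.** *Let $N=2186$ and*
$$A=(1,3,9,27,81,243,729,\ 457,1371,1927,1409,2041,1751,881).$$
*Over every field, both $\operatorname{Hilb}(A;N)$ and $H_{(A,N)}$ have an isolated reduced point other than the distinguished point. In particular, both are disconnected.*

The entries of $A$ sum to $5N$, so the group lies in $SL_{14}$.

Call a scheme *binomial* if it is the spectrum of a quotient of $\mathbb Z[\eta_1,\dots,\eta_m]$ by monomials and differences of two monomials.

**Theorem B.** *For every $D\ge1$ there are an explicit list $A_D$ of 168 positive integers and an integer $N_D$, all of size $O(D^{10})$, with the following properties. Let $H$ be either $\operatorname{Hilb}(A_D;N_D)$ or $H_{(A_D,N_D)}$.*

1. *Over every field, $H$ has at least $2^{3D^2}$ connected components.*
2. *Let $Y$ be any binomial scheme. For all sufficiently large $D$, the scheme $Y\times\mathbb G_m^{32}$ is isomorphic over $\mathbb Z$ to an open subscheme of $H$ that misses the connected component of the distinguished point.*

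Conversely, it is known that all toric Hilbert schemes, and all $G$-Hilbert schemes of finite diagonal groups, are covered by binomial schemes [St1; PS; HS, §5]. Indeed, on a chart where a chosen monomial $b_g$ generates degree $g$, write $m=\eta_m b_{\deg m}$. The equations are $\eta_{b_g}=1$ and $\eta_{fm}=\eta_m\eta_{fb_{\deg m}}$.

So Theorem B classifies the singularity types in Vakil's sense, that is, up to smooth morphisms.

**Corollary C.** *The singularity types of toric Hilbert schemes are exactly those of binomial schemes. All occur for monomial curves in $\mathbb A^{169}$, and on $G$-Hilbert schemes of cyclic groups acting on $\mathbb A^{168}$. In particular, in both families:*

1. *Every affine toric variety, normal or not, times $\mathbb G_m^{32}$, is an open subset of a non-coherent component.*
2. *There are generically non-reduced components of every multiplicity $\ell\ge2$.*
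3. *Every cyclotomic field is the field of definition of a component over $\overline{\mathbb Q}$.*

For these three statements, take $Y$ to be the toric variety, $\operatorname{Spec}\mathbb Z[\eta]/(\eta^\ell)$, and $\operatorname{Spec}\mathbb Z[\eta]/(\eta^\ell-1)$. By (1), every strongly convex rational polyhedral cone occurs in the normal fan of one of Birkner's polytopes.

The idea of the proofs is to remove a corner from a monomial staircase and refill it with tiles that obstruct one another's deformations. The cyclic pattern of obstructions is a version of Santos's locally acyclic orientations without reversible edges [Sa]. The staircase is a notched cube, as in [Ste]. Encoding equations by elementary relations, and then embedding the resulting space in a Hilbert scheme, is in the spirit of Mnëv's theorem and of [V, J].

## 2. Two general lemmas

We use the multigraded Hilbert scheme of Haiman and Sturmfels [HS]. It is quasi-projective over $\mathbb Z$ and represents graded quotients whose pieces are locally free of prescribed finite ranks.

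The *support* of a graded module is the set of degrees in which it is nonzero. For a monomial ideal $J\subset S$, let $Z(J)$ be the closed subscheme of the Hilbert scheme that parametrises quotients of $S/J$. If $J\neq0$, it does not contain the distinguished point.

**Lemma 1.** *Suppose that*
$$\operatorname{Hom}_S(J,R)_0=0\quad\text{for every field-valued point }R\text{ of }Z(J).\tag{1}$$
*Then $Z(J)$ is an open and closed subscheme.*

*Proof.* Let $(\mathcal O,\mathfrak m,\kappa)$ be the local ring of the Hilbert scheme at a point $R$ of $Z(J)$. Let $\mathcal E$ be the universal quotient over $\mathcal O$. Its graded pieces are free, and the ideal $\mathfrak a$ of $Z(J)$ is generated by the coordinates of the images of elements of $J$. The map
$$J\to\mathfrak a\mathcal E/\mathfrak m\mathfrak a\mathcal E=(\mathfrak a/\mathfrak m\mathfrak a)\otimes_\kappa R$$
is $S$-linear of degree zero, so it vanishes. Hence $\mathfrak a=\mathfrak m\mathfrak a$, and $\mathfrak a=0$ by Nakayama's lemma. ∎

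**Lemma 2.** *Let $A$ consist of positive integers, and let $\Sigma\subset\mathbb N$ be the support of $S/J$. Suppose that $\Sigma$ maps bijectively to $\mathbb Z/N$, and that $\Sigma+N\mathbb N$ is the semigroup generated by $A$ and $N$. Give a new variable $t$ degree $N$.*

*Then $Z(J)\subset\operatorname{Hilb}(A;N)$ is isomorphic to $Z(JS[t])\subset H_{(A,N)}$. If the first satisfies (1), so does the second.*

*Proof.* Send $R$ to $R[t]$. Conversely, given a point $R'$ of $Z(JS[t])$ over any base ring, let $R$ be the image of $S/J$. This is the sum of the pieces of $R'$ with degrees in $\Sigma$. The surjection $R[t]\to R'$ is an isomorphism, because in each degree both sides are locally free of the same rank.

A degree zero map $JS[t]\to R[t]$ gives a map $J\to R$ of degree zero modulo $N$ on setting $t=1$. This substitution is injective on each graded piece, which proves the last claim. ∎

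## 3. Proof of Theorem A

Let $S=\mathbb Z[x_i,w_i: i\in\mathbb Z/7]$, where $x_0,\dots,x_6,w_0,\dots,w_6$ have the degrees listed in Theorem A. Modulo $N=3^7-1$ we have $\deg x_i=3^i$ and $\deg w_i=457\cdot3^i$. So shifting all indices by one multiplies degrees by the unit $3$.

We write exponent vectors as strings. For example,
$$m_0=x^{1221210}=x_0x_1^2x_2^2x_3x_4^2x_5$$
has degree 457. Let $m_i$ be its shift by $i$.

Let $J$ be generated by all shifts of the fifteen monomials $m$ in the first column of this table. A monomial is *standard* if it is not in $J$.

| $m$ | degree mod $N$ | $s(m)$ | $f$ | $m'$ |
|---|---|---|---|---|
| $x_2^3$ | 27 | $x_3$ | $w_0$ | $w_0x_2$ |
| $m_0$ | 457 | $w_0$ | $x_3x_5x_6$ | $m_1$ |
| $w_0x_0x_3x_6$ | 1214 | $w_6x_2x_4x_5$ | $x_5$ | $w_0x_0x_5x_6$ |
| $w_0x_0x_5x_6$ | 1430 | $w_3x_1x_2^2$ | $x_6$ | $w_0x_0x_6^2$ |
| $w_0x_0x_6^2$ | 1916 | $w_5x_1x_4^2$ | $x_3$ | $w_0x_0x_3x_6$ |
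| $w_0x_0^2$ | 459 | $x^{0002210}$ | $x_1$ | $w_0x_1$ |
| $w_0x_1$ | 460 | $x^{1002210}$ | $x_2$ | $w_0x_2$ |
| $w_0x_2$ | 466 | $x^{1202210}$ | $x_0x_6^2$ | $w_0x_0x_6^2$ |
| $w_0x_3^2$ | 511 | $x^{1220020}$ | $x_4$ | $w_0x_4$ |
| $w_0x_4$ | 538 | $x^{1221020}$ | $x_0x_3x_6$ | $w_0x_0x_3x_6$ |
| $w_0x_5^2$ | 943 | $x^{1221201}$ | $x_0x_6$ | $w_0x_0x_5x_6$ |
| $w_0^2$ | 914 | $x^{2120201}$ | $x_1$ | $w_0x_1$ |
| $w_0w_1$ | 1828 | $x^{1021112}$ | $x_4$ | $w_0x_4$ |
| $w_0w_2$ | 198 | $x^{0011200}$ | $x_1$ | $w_0x_1$ |
| $w_0w_3$ | 1866 | $x^{0100212}$ | $x_1$ | $w_0x_1$ |

**Step 1: the standard monomials have degrees $0,1,\dots,N-1$, each exactly once.**

For $\gamma\in\{0,1,2\}^7$ put $[\gamma]=\prod x_i^{2-\gamma_i}$. By ternary expansion, the $[\gamma]$ with $\gamma\ne0$ have exactly these degrees.

Write $m_i=[\delta_i]$, so that $\delta_0=(1,0,0,1,0,1,2)$. The support of $\delta_i$ is $F_i=i+\{0,3,5,6\}$. The standard monomials are:

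- the $[\gamma]$ with $\gamma\not\le\delta_i$ for every $i$;
- the $w_ix^{\delta_i-\gamma}$ with $0\le\gamma\le\delta_i$, except when $\gamma$ is the indicator vector of a subset of $F_i\setminus\{i\}$ with at most two elements.

The monomial $w_ix^{\delta_i-\gamma}$ has the degree of $[\gamma]$. So we must show that every nonzero $\gamma$ lying below some $\delta_j$ occurs in the second list for exactly one $i$.

If $\gamma$ has an entry 2, the position of that entry determines $i$. Otherwise $\gamma$ is the indicator vector of a set $E$. If $|E|\ge3$, then $i$ is unique because distinct sets $F_i$ meet in two points. If $|E|\le2$, we need $i\in E\subset F_i$. Exactly one $i$ satisfies this, because $\{3,5,6\}$ contains exactly one of $\pm k$ for each $k\neq0$ in $\mathbb Z/7$.

**Step 2: condition (1) holds.**

In each row of the table:

- $s(m)$ is coprime to $m$ and has the same degree modulo $N$;
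- $m'\ne m$ is a listed generator, or a shift of one, that divides $fm$;
- $fs(m)$ is standard, and hence so is $s(m)$.

The first two assertions are read off directly. For the third, in the first five rows $fs(m)$ divides a shift of the standard monomial $w_0x_3x_5x_6^2$. In the other rows it is an $x$-monomial with exponents at most 2. Each $m_i$ omits only one variable, so we need only consider the four products that omit just one variable:
$$x^{2202212},\qquad x^{2222021},\qquad x^{2221202},\qquad x^{1021212}.$$
The $m_i$ omitting the same variables are, respectively,
$$x^{2101221},\qquad x^{2121012},\qquad x^{2212101},\qquad x^{1012212},$$
and none divides the monomial above it. By symmetry, the three assertions hold for all shifts of the rows.

Let $\kappa$ be a field and let $\varphi:J\to\kappa\otimes S/J$ have degree zero modulo $N$. Then $\varphi(m)=\lambda_ms(m)$ with $\lambda_m\in\kappa$. Write $fm=f'm'$, so that
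$$\lambda_m\,fs(m)=\lambda_{m'}\,f's(m').$$
If $f's(m')$ were standard, it would equal $fs(m)$ by Step 1. Then $m/s(m)=m'/s(m')$. Both fractions are in lowest terms, so $m=m'$, a contradiction. Thus the right side is zero, and $\lambda_m=0$.

By Step 1, $Z(J)=\operatorname{Spec}\mathbb Z$. Lemmas 1 and 2, with $\Sigma=\{0,\dots,N-1\}$, prove Theorem A. ∎

## 4. A universal family of Quot schemes

We now begin the proof of Theorem B. This section produces arbitrary binomial schemes from modules with three generators in six variables. Sections 5–7 embed the resulting Quot schemes in a Hilbert scheme.

Grade $P=\mathbb Z[u_1,u_2,u_3,v_1,v_2,v_3]$ by
$$\Lambda=\mathbb Z^6/\mathbb Z(1,1,1,-1,-1,-1).$$
Fix $D\geq 1$. Consider the free module $Pe_1\oplus Pe_2\oplus Pe_3$, with $\deg e_i=\deg (u_iv_i)^D$. Put
$$X_D=\{(a,b)\in\mathbb Z^2:\ |a|,\ |b|,\ |a+b|\le D\}.$$
This set has $3D^2+3D+1$ elements. For $\theta=(a,b)\in X_D$, let $(\alpha_1,\alpha_2,\alpha_3)=(a+b,b,0)$ and
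$$\nu_i(\theta)=\prod_{j\ne i}u_j^{D+\alpha_j-\alpha_i}\,v_j^{D-\alpha_j+\alpha_i}.$$

The three monomials $\nu_i(\theta)e_i$ have the same degree, and they are the only monomials of the free module in that degree. Indeed, the exponent vectors representing that degree are
$$(D+\alpha_j-k;\ D-\alpha_j+k)_{j=1,2,3},\qquad k\in\mathbb Z,$$
and divisibility by $(u_iv_i)^D$ forces $k=\alpha_i$.

Fix a nonempty subset $\Theta\subset X_D$. Call $\mu e_i$ *live* if $\mu$ divides $\nu_i(\theta)$ for some $\theta\in\Theta$. Multiplying by $\nu_i(\theta)/\mu$ shows that

$$\text{every monomial having the degree of a live monomial is live.}\tag{2}$$

Let $L_\Theta$ be the quotient of the free module by the monomials that are not live. Let $Q_\Theta$ parametrise the graded quotient modules of $L_\Theta$ that are locally free of rank one in every degree of its support. It is a closed subscheme of a product of projective spaces.

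**Lemma 3.** *$Q_\Theta$ has an open subscheme*
$$Q_\Theta^\circ=\operatorname{Spec}\ \mathbb Z[f_a,g_b,h_{a+b}:(a,b)\in\Theta]\big/\big(h_{a+b}-f_ag_b:(a,b)\in\Theta\big).$$

*Proof.* The multiplication used for (2) also shows that each degree of $L_\Theta$ contains at most one monomial for each $e_i$. Let $Q^\circ_\Theta$ be the open locus where, in each degree, the monomial with the largest index $i$ generates the quotient.

The monomials $\nu_1(\theta),\nu_2(\theta),\nu_3(\theta)$ have no common factor. So only the degrees of the $\nu_i(\theta)e_i$ contain three monomials.

Let $\mu e_i$ and $\mu'e_j$, with $i<j$, be live of equal degree. For some $\theta\in\Theta$,
$$\frac{\mu}{\mu'}=\frac{\nu_i(\theta)}{\nu_j(\theta)}=\Big(\frac{u_jv_j}{u_iv_i}\Big)^D\Big(\frac{v_1v_2v_3}{u_1u_2u_3}\Big)^{\alpha_i-\alpha_j}.$$
So the pair is a multiple of a coprime pair that depends only on $i$, $j$ and $\alpha_i-\alpha_j$. The greatest common divisor of $\nu_i(\theta)$ and $\nu_j(\theta)$ has total degree $2D-|\alpha_i-\alpha_j|>0$. Hence the degree of the coprime pair contains only those two monomials.

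On $Q_\Theta^\circ$, the first member of the coprime pair is a scalar times the second. Call this scalar $f_a$, $g_b$ or $h_{a+b}$ according as $(i,j)$ is $(1,2)$, $(2,3)$ or $(1,3)$. The same relation holds for every multiple of the pair, so these scalars determine the quotient. In the degree of $\nu_i(\theta)e_i$ they must satisfy $h_{a+b}=f_ag_b$.

Conversely, suppose these equations hold. The relations attached to all live pairs then span a submodule of $L_\Theta$, and the quotient is free of rank one in each degree of the support. ∎

**Lemma 4.** *For every binomial scheme $Y$ there is a finite nonempty $\Theta\subset\mathbb Z^2$ such that $(Y\sqcup\operatorname{Spec}\mathbb Z)\times\mathbb G_m^4$ is an open subscheme of $Q_\Theta^\circ$.*

*Proof.* Adjoin a variable $\xi$ to a presentation of $Y$. Impose $\xi^2=\xi$ and $\xi\eta_i=\xi$, and replace each monomial equation $\mu=0$ by $\mu=\xi$. The result is $Y^+=Y\sqcup\operatorname{Spec}\mathbb Z$, presented by differences of monomials.

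By introducing variables for partial products, we can present $Y^+$ in variables $\eta_0,\dots,\eta_m$ by $\eta_0=1$ and homogeneous quadratic equations. Write these as
$$\eta_{i(2\rho)}\,\eta_{j(2\rho+1)}=\eta_{i(2\rho+1)}\,\eta_{j(2\rho)}\qquad(0\le\rho<n),\tag{3}$$
with functions $i,j:\{0,\dots,2n-1\}\to\{0,\dots,m\}$. After adding trivial equations, every variable occurs in (3).

Put $\ell=\max(m,2n)$. Let $\Theta$ consist of the following pairs:

1. $(3r,3s)$ for $|r|,|s|,|r+s|\le\ell$;
2. $(3k+1,\ 3(i(k)-k))$ and $(3(j(k)-k),\ 3k+1)$ for $0\le k<2n$;
3. $(6\rho+1,\ 6\rho+4)$ and $(6\rho+4,\ 6\rho+1)$ for $0\le\rho<n$.

Invert all coordinates whose index is divisible by 3. The first family of equations then says exactly that
$$f_{3r}=\lambda_1\tau^r,\qquad g_{3r}=\lambda_2\tau^r,\qquad h_{3r}=\lambda_1\lambda_2\tau^r$$
for three free units $\lambda_1,\lambda_2,\tau$.

Define coordinates $\eta_i$ by $h_{3i+1}=\lambda_1\lambda_2\tau^i\eta_i$. The second family says
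$$f_{3k+1}=\lambda_1\tau^k\eta_{i(k)},\qquad g_{3k+1}=\lambda_2\tau^k\eta_{j(k)}.$$
The third family eliminates $h_{12\rho+5}$ and imposes (3). Inverting $\eta_0$ gives $Y^+\times\mathbb G_m^4$. ∎

## 5. An auxiliary algebra and eight pairs of modules

Put $d=12D+3$ and $K=d^5$. Assign weights to eight variables as follows.

| $u_1$ | $u_2$ | $u_3$ | $v_1$ | $v_2$ | $v_3$ | $z_0$ | $z_1$ |
|---|---|---|---|---|---|---|---|
| $1$ | $d$ | $d^4$ | $d^2$ | $d^3$ | $1+d+d^4-d^2-d^3$ | $K$ | $K+1$ |

Monomials of $P$ of total degree at most $6D+1$ have weight less than $K$. Moreover,

$$\text{two such monomials have equal weight if and only if they have equal }\Lambda\text{-degree.}\tag{4}$$

To see this, let $(\alpha;\beta)$ be the difference of their exponent vectors. Its weight is
$$(\alpha_1+\beta_3)+(\alpha_2+\beta_3)d+(\beta_1-\beta_3)d^2+(\beta_2-\beta_3)d^3+(\alpha_3+\beta_3)d^4.$$
Each coefficient has absolute value less than $d$. So the sum vanishes exactly when every coefficient does.

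The integers $N_1=3^8-1=2^5\cdot5\cdot41$ and $N_2=10^8-1$ are coprime. Let $M$ be the least integer that is at least $K^2+K$ and coprime to $N_1N_2$.

Order the monomials of each weight first by total degree in the $u_i,v_i$, and then lexicographically with $u_1$ the largest variable. Let $b_n$ be the least monomial of weight $n$. The order is compatible with multiplication, so $\{b_0,\dots,b_{M-1}\}$ is closed under taking divisors. It is therefore the basis of a monomial algebra
$$B=P[z_0,z_1]/I.$$

**Lemma 5.**

1. *All eight variables are nonzero in $B$. A monomial of $P$ of total degree at most $6D+1$ lies in $I$ if and only if it is divisible by $u_1u_2u_3$.*
2. *For $M-K\le n<M$, every variable annihilates $b_n$.*
3. *Let $m$ be a minimal generator of $I$, and let $s(m)$ be the basis monomial of the same weight modulo $M$. Then $m$ and $s(m)$ are coprime.*
4. *The only minimal generator of $I$ that is a power of $u_1$ is $u_1^d$, and $s(u_1^d)=u_2$.*

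*Proof.* (1) The assertion about $z_0,z_1$ follows from the choice of order. By (4), a monomial of $P$ of degree at most $6D+1$ can be made smaller only by multiplying it by a positive power of $v_1v_2v_3/u_1u_2u_3$.

(2) Every integer $n\ge K^2$ is a nonnegative combination of $K$ and $K+1$. So the basis monomials of weight at least $M-K$ involve only $z_0,z_1$. Multiplying one of them by $u_i$ or $v_i$ therefore gives zero. Multiplying by $z_j$ gives weight at least $M$.

(3) If a variable $\zeta$ divided both, then $m/\zeta$ and $s(m)/\zeta$ would be distinct basis monomials with congruent weights.

(4) The only monomials of weight at most $d$ are powers of $u_1$ and the variable $u_2$. ∎

Give $e_i$ the weight $M-K+\operatorname{wt}(u_iv_i)^D$, and let $z_0,z_1$ act on $L_\Theta$ by zero. If $\mu e_i$ is live, then $\mu$ has degree at most $4D$ and does not involve $u_i$. So $L_\Theta$ is a $B$-module, by Lemma 5(1). By (4), its weight spaces are its $\Lambda$-graded pieces. Its support $U_\Theta$ lies in $[M-K,M-1]$.

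Define eight pairs $(L^0,L^1)$ of graded $B$-modules:

- $(B/\zeta B,\ \zeta B)$, for each of the seven variables $\zeta\ne u_1$;
- $\big(B/(b_n:n\in U_\Theta),\ L_\Theta\big)$.

The *distinguished generators* are $1$ for each $L^0$, the element $\zeta$ for $\zeta B$, and $e_1,e_2,e_3$ for $L_\Theta$. There are 18 in all, and their weights do not depend on $\Theta$. Each module is the direct sum of the cyclic submodules that its distinguished generators generate.

In each pair, the two supports partition $[0,M-1]$. For the last pair this uses Lemma 5(2).

Let $e$ be a distinguished generator of $L^\varepsilon$. Call a monomial $\mu$ an *exit monomial* for $e$ if $\operatorname{wt}\mu+\operatorname{wt}e$, reduced modulo $M$, lies in the support of $L^{1-\varepsilon}$.

**Lemma 6.** *The annihilator of $e$ in $P[z_0,z_1]$ is generated by $I$ and the exit monomials for $e$.*

*Proof.* These elements annihilate $e$. For $L^0$ the converse is immediate.

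The annihilator of $\zeta$ is generated by $I$ and the monomials $m/\zeta$, where $m$ is a minimal generator of $I$ divisible by $\zeta$. These are exit monomials by Lemma 5(3).

The annihilator of $e_i$ is generated by $z_0,z_1$ and the minimal $\mu\in P$ for which $\mu e_i$ is not live. The weight of $z_je_i$ reduces into $[0,K]$, which misses $U_\Theta$. Each minimal $\mu$ has degree at most $4D+1$. So $\mu e_i$ has weight in $[M-K,M-1]$, and this weight is outside $U_\Theta$ by (2) and (4). ∎

## 6. Two tilings of a corner

Let $\Omega=\{\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k\}$ be the quaternion group. Its eight *blocks* are the left translates of $\Delta=\{1,\mathbf i,\mathbf j,\mathbf k\}$. The blocks containing $1$ are
$$\{1,\mathbf i,\mathbf j,\mathbf k\},\quad\{1,-\mathbf i,\mathbf j,-\mathbf k\},\quad\{1,-\mathbf i,-\mathbf j,\mathbf k\},\quad\{1,\mathbf i,-\mathbf j,-\mathbf k\}.$$
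So each point lies in four blocks, and distinct blocks share at most two points.

A *face* is a nonempty subset of a block. For $F=g\Delta$, put $\pi_0(F)=g$ and $\pi_1(F)=g\mathbf i$. For $\varepsilon\in\{0,1\}$, say that $F$ is an *$\varepsilon$-owner* of a face $E$ if $E\subset F$ and either $|E|\ge3$ or $\pi_\varepsilon(F)\in E$.

**Lemma 7.** *Every face has exactly one $\varepsilon$-owner.*

*Proof.* For $|E|\ge3$, use the bound on intersections. For $|E|=1$, use that $\pi_\varepsilon$ is a bijection.

The block with $\pi_\varepsilon(F)=p$ is $p\,\mathbf i^{-\varepsilon}\Delta$. For a two-element face $\{p,q\}$, the element $p^{-1}q$ has order four. By the displayed list, exactly one of $p^{-1}q$ and $q^{-1}p$ lies in $\mathbf i^{-\varepsilon}\Delta$. ∎

Number the points of $\Omega$ by $0,\dots,7$ in any way, and read these numbers cyclically. For an integer $c\ge3$, put
$$C=\mathbb Z[x_p:p\in\Omega]\Big/\Big(x_p^c\ (p\in\Omega),\ \prod_px_p^{c-1}\Big),\qquad\operatorname{wt}x_p=c^p.$$
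A basis is given by the monomials
$$[\gamma]=\prod_p x_p^{c-1-\gamma_p},\qquad 0\ne\gamma\in\{0,\dots,c-1\}^\Omega.$$
Their weights are $0,\dots,c^8-2$, each occurring once. For a face $E$ with indicator vector $1_E$, write $[E]=[1_E]$. The $[E]$ span an ideal $\mathfrak n\subset C$, generated by the $[F]$ for blocks $F$.

For a block $F$ and a type $\varepsilon$, define:

- the *outer monomials*: $x_p$ for $p\notin F$, and $x_p^2$ for $p\in F$;
- the *inner monomials*: $x_{\pi_\varepsilon(F)}x_p$ for $p\in F\setminus\{\pi_\varepsilon(F)\}$.

The *tile* $T_F^\varepsilon$ is the quotient of $\mathbb Z[x]$ by these monomials, with its generator placed in the weight of $[F]$. It is a $C/\mathfrak n$-module, because each generator of $\mathfrak n$ involves all eight variables.

A basis of $T_F^\varepsilon$ consists of the squarefree monomials $x^{F\setminus E}$, where $E$ has $\varepsilon$-owner $F$. This basis element has the weight of $[E]$. So, by Lemma 7, the supports of the eight tiles of either type partition the support of $\mathfrak n$.

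**Lemma 8.** *Take weights modulo $c^8-1$.*

1. *If $\mu$ is outer for $F$, then $\mu[F]$ has the weight of a basis monomial outside $\mathfrak n$.*
2. *For any blocks $F,\tilde F$, the product $[F][\tilde F]$ has the weight of $[1_F+1_{\tilde F}]$, which is a basis monomial outside $\mathfrak n$.*

*Proof.* The weight of $[\gamma]$ is congruent to $-\sum\gamma_pc^p$. This gives (2), since the entries of $1_F+1_{\tilde F}$ are at most 2 and sum to 8.

In (1), let $x_p$ be the variable in $\mu$. The relevant vector $\gamma$ has $\gamma_p=-1$ and agrees with $1_F$ elsewhere. Let $q$ be the first point of $F$ after $p$ in cyclic order. Then
$$c^q-c^p\equiv(c-1)(c^p+\dots+c^{q-1}).$$
So we may replace $\gamma_p,\dots,\gamma_{q-1}$ by $c-1$, and $\gamma_q$ by $0$. The new vector has an entry $c-1\ge2$, so it is not the indicator vector of a face. ∎

## 7. Proof of Theorem B

### The construction

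Use the notation $C,\mathfrak n,[\gamma],T_F^\varepsilon$ of Section 6 with $c=3$. Take a second copy with $c=10$, in variables $y_p$, and write $C',\mathfrak n',[\gamma]'$. In the second copy we use only the tiles of type 0, written $T'_{F'}$.

Label the eight pairs of Section 5 by the eight blocks, as $(L^0_{F'},L^1_{F'})$. Define
$$\bar R=\frac{C\otimes C'}{\mathfrak n\otimes\mathfrak n'}\otimes B,\qquad W=\bigoplus_{F,F',\varepsilon}T_F^\varepsilon\otimes T'_{F'}\otimes L^\varepsilon_{F'}.$$
Then $W$ is an $\bar R$-module. Let $\mathcal R_\Theta=\bar R\oplus W$ be the algebra in which $W^2=0$.

The three weights give a $\mathbb Z^3$-grading. Abbreviate $(\operatorname{wt}[E],\operatorname{wt}[E']',n)$ to $(E,E',n)$. For faces $E,E'$ and $0\le n<M$, this degree occurs in exactly one summand of $W$:

- $F'$ is the 0-owner of $E'$;
- $\varepsilon$ is determined by $n\in\operatorname{supp}L^\varepsilon_{F'}$;
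- $F$ is the $\varepsilon$-owner of $E$.

Hence the supports of $\bar R$ and of the summands of $W$ partition the box
$$[0,N_1)\times[0,N_2)\times[0,M).\tag{5}$$

For blocks $F,F'$ and each distinguished generator $e$ of $L^0_{F'}$ or $L^1_{F'}$, introduce a variable $w=w(F,F',e)$ of degree $(F,F',\operatorname{wt}e)$. It maps to the corresponding generator of $W$. There are $8\cdot18=144$ such variables.

Together with the 24 variables $x,y,u,v,z$, they generate a polynomial ring $S$ in 168 variables. The ring $S$ and its grading depend only on $D$. We have $\mathcal R_\Theta=S/J_\Theta$. By Lemma 6, the monomial ideal $J_\Theta$ is generated by:

- (a) $w\mu$, where $\mu$ is an inner monomial of one of the two tiles of $w$;
- (b) $w\mu$, where $\mu$ is an outer monomial of one of these tiles, or an exit monomial for $e$;
- (c) all products $w\tilde w$, including squares;
- (d) all $[F][F']'$;
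- (e) the defining monomials of $C$ and $C'$;
- (f) the minimal generators of $I$.

Put $N_D=N_1N_2M$. Convert a degree $(i,j,n)$ into the integer
$$N_2M\,i+N_1M\,j+N_1N_2\,n,$$
and let $A_D$ list the resulting degrees of the variables. They are positive and less than $3N_D=O(D^{10})$.

By the Chinese remainder theorem, the grading modulo $N_D$ is the grading by $\mathbb Z/N_1\times\mathbb Z/N_2\times\mathbb Z/M$. The image $\Sigma$ of the box (5) contains one integer in each residue class. Also, $\Sigma+N_D\mathbb N$ is the semigroup generated by $N_2M$, $N_1M$ and $N_1N_2$. These are the degrees of $x_0$, $y_0$ and $u_1$, so Lemma 2 applies to $J_\Theta$.

### The closed subscheme

**Proposition 9.** *The subscheme $Z(J_\Theta)\subset\operatorname{Hilb}(A_D;N_D)$ is isomorphic to $Q_\Theta^8$.*

*Proof.* Work over any base ring, and consider a quotient of $\mathcal R_\Theta$ of rank one in every degree. The supports in (5) are disjoint, so its kernel splits over $\bar R$ and the summands of $W$.

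All of these already have rank one throughout their supports, except possibly the eight summands $T_F^1\otimes T'_{F'}\otimes L_\Theta$. So the kernel lies in those eight. Since $W^2=0$, choosing the kernel amounts to choosing, independently, a quotient module $V$ of each of them with rank one throughout its support.

The part of $V$ in degrees $(F,F',*)$ is a quotient $\bar L$ of $L_\Theta$, and so is a point of $Q_\Theta$. The surjection $T_F^1\otimes T'_{F'}\otimes\bar L\to V$ is an isomorphism by comparison of ranks. Conversely, every point $\bar L$ of $Q_\Theta$ gives such a $V$. ∎

### Openness

**Proposition 10.** *The ideal $J_\Theta$ satisfies condition (1).*

*Proof.* Let $R$ be a field-valued point, and let $\varphi:J_\Theta\to R$ be $S$-linear of degree zero. Every graded piece of $R$ is one-dimensional.

The description of $R$ in Proposition 9 gives two rules for multiplication on its piece of degree $(E,E',n)$. Let $\varepsilon$ be the type of that piece, which depends only on $E'$ and $n$.

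- For a face $E_1\subset E$, multiplication by $x^{E\setminus E_1}$ is injective if $E$ and $E_1$ have the same $\varepsilon$-owner, and zero otherwise.
- For a face $E_1'\subset E'$, multiplication by $y^{E'\setminus E'_1}$ is injective if $E'$ and $E'_1$ have the same 0-owner, and zero otherwise.

We show that $\varphi$ vanishes on each kind of generator.

**Generators (a).** Let $w=w(F,F',e)$ with $e\in L^\varepsilon_{F'}$. Write $F=\{\pi,p,q,r\}$ with $\pi=\pi_\varepsilon(F)$, and consider $wx_\pi x_p$.

The face $\{q,r\}$ has an $\varepsilon$-owner $\tilde F\ne F$. Name $q,r$ so that $\pi_\varepsilon(\tilde F)=q$. Then $\tilde F$ owns $\{q\}$. It does not own $\{p,q\}$, since otherwise it would share three points with $F$. Now
$$x_r\,\varphi(wx_\pi x_p)=x_p\,\varphi(wx_\pi x_r).$$
On the left, multiplication goes from $\{q,r\}$ to $\{q\}$ and is injective. On the right, it goes from $\{p,q\}$ to $\{q\}$ and is zero. So $\varphi(wx_\pi x_p)=0$. The same argument applies to inner monomials in $y$.

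**Generators (b) and (c).** Let $m$ be such a generator, divisible by $w=w(F,F',e)$ with $e\in L^\varepsilon_{F'}$. For every inner monomial $f$ of $w$,
$$f\varphi(m)=(m/w)\,\varphi(fw)=0.$$
So it suffices to find an inner monomial $f$ that does not annihilate $R_{\deg m}$.

*Suppose $m=w\mu$, with $\mu$ outer in $x$.* By Lemma 8(1), $R_{\deg m}$ is spanned by a monomial $[\gamma][F']'b_n$ of $\bar R$ with $[\gamma]\notin\mathfrak n$. An inner monomial in $y$ sends it to $[\gamma][E']'b_n$ with $|E'|=2$, which is nonzero. If $\mu$ is outer in $y$, use an inner monomial in $x$ in the same way.

*Suppose $m=w\tilde w$.* By Lemma 8(2), $R_{\deg m}$ is spanned by
$$[1_F+1_{\tilde F}]\,[1_{F'}+1_{\tilde F'}]'\,b_n,$$
whose first factor is outside $\mathfrak n$. An inner monomial of $w$ in $y$ lowers two positive entries of the second vector by one. That vector remains nonzero, so the product is nonzero.

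*Suppose $m=w\mu$, with $\mu$ an exit monomial.* Then $\deg m=(F,F',n)$ has type $1-\varepsilon$. Choose $p\in F\setminus\{\pi_0(F),\pi_1(F)\}$ and put $f=x_{\pi_\varepsilon(F)}x_p$. The face $F\setminus\{\pi_\varepsilon(F),p\}$ contains $\pi_{1-\varepsilon}(F)$, so its $(1-\varepsilon)$-owner is $F$. Thus $f$ acts injectively.

**Generators (d).** Given $F,F'$, choose a block $\tilde F'\ne F'$ containing $\pi_0(F')$. The face $E'=F'\cap\tilde F'$ has 0-owner $F'$. In the relation
$$y^{F'\setminus E'}\varphi([F][F']')=y^{\tilde F'\setminus E'}\varphi([F][\tilde F']'),$$
multiplication is injective on the left and zero on the right. So $\varphi([F][F']')=0$.

**Generators (e).** Let $m$ be $x_p^3$ or $\prod_qx_q^2$; in the second case choose any $p$. Then $R_{\deg m}$ is spanned by $s=x_{p+1}$ or $s=1$, respectively.

Take $w=w(F,F',1)$ with $p+1\in F$, so that $ws\ne0$. The monomial $wm$ is divisible by $wx_p^2$, and hence by a generator of kind (b). Thus $w\varphi(m)=0$, which forces $\varphi(m)=0$. The defining monomials of $C'$ are treated in the same way.

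**Generators (f).** Let $m$ be a minimal generator of $I$. Then $R_{\deg m}$ is spanned by $s(m)$.

Suppose first that a variable $\zeta\ne u_1$ divides $m$. Let $F'$ label the pair $(B/\zeta B,\zeta B)$, and take $w=w(F,F',1)$ for any $F$. By Lemma 5(3), $ws(m)\ne0$. Since $\zeta$ is an exit monomial for $1$,
$$w\varphi(m)=(m/\zeta)\,\varphi(w\zeta)=0.$$
So $\varphi(m)=0$. In particular, $\varphi(u_1u_2u_3)=0$.

The only remaining generator is $u_1^d$, with $s(u_1^d)=u_2$. We have
$$u_2u_3\,\varphi(u_1^d)=u_1^{d-1}\varphi(u_1u_2u_3)=0.$$
By Lemma 5(1), $u_2^2u_3\ne0$ in $B$. So $\varphi(u_1^d)=0$. ∎

### Conclusion

By Propositions 9 and 10 and Lemmas 1 and 2, both schemes in Theorem B contain an open and closed subscheme
$$Z_\Theta\cong Q_\Theta^8$$
for every nonempty $\Theta\subset X_D$. None contains the distinguished point. Each is nonempty over every field, by Lemma 3.

These subschemes are pairwise disjoint. Suppose $\theta\in\Theta\setminus\Theta'$, and let $n$ be the weight of $\nu_1(\theta)e_1$. This monomial is live for $\Theta$ but not for $\Theta'$. So $n\in U_\Theta\setminus U_{\Theta'}$, by (2) and (4). Let $F'$ label the eighth pair, and put $w=w(F,F',1)$. The monomial $wb_n$ vanishes at every point of $Z_\Theta$ and at no point of $Z_{\Theta'}$.

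There are therefore at least $2^{|X_D|}-1\ge2^{3D^2}$ connected components. This proves part (1).

Given $Y$, choose $\Theta$ by Lemma 4. For all large $D$ we have $\Theta\subset X_D$, and $Q_\Theta$ contains both $Y\times\mathbb G_m^4$ and $\mathbb G_m^4$ as open subschemes. Take the first in one factor of $Q_\Theta^8$ and the second in the other seven. This gives an open subscheme $Y\times\mathbb G_m^{32}$ of $Z_\Theta$, and proves part (2). ∎

We do not claim that the numbers of variables are minimal. By [MT] and Theorem A, the least $n$ for which a monomial curve in $\mathbb A^n$ has a disconnected toric Hilbert scheme satisfies $4\le n\le15$. For cyclic groups, the least $n$ satisfies $3\le n\le14$.
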